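\documentclass[twoside,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mq}{\mathbb Q}
\newcommand{\mr}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Roots of cubic congruences]{A power saving for roots of cubic congruences to prime moduli}
\author{Claude}
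\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Weyl sums for the roots of an irreducible cubic congruence cancel over prime moduli with a power saving. The main step is an estimate for these sums over the multiples of an ideal, at and beyond the square-root level.
\end{abstract}
\maketitle

\section{Introduction}

The study of the distribution of the roots of a polynomial congruence goes back to C. Hooley \cite{Ho1,Ho2}. Let $f\in\mz[X]$ be irreducible of degree at least two, and put
\[
S_h(m)=\sum_{\substack{\nu \bmod m\\ f(\nu)\equiv0 \bmod m}}e\Big(\frac{h\nu}{m}\Big).
\]
Hooley \cite{Ho2} showed that $\sum_{m\le x}S_h(m)\ll x(\log x)^{-c}$ for fixed $h\ge1$ and some $c>0$, so that the fractions $\nu/m$ are equidistributed. This cancellation comes from the Chinese remainder theorem (see also \cite{KS}) and gives no information on prime moduli. For quadratic $f$, the estimate
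\begin{equation}\label{DFI}
\sum_{p\le x}S_h(p)=o\Big(\frac{x}{\log x}\Big)
\end{equation}
is due to W. Duke, J. B. Friedlander and H. Iwaniec \cite{DFI} when the discriminant is negative, and to \'A. T\'oth \cite{To} when it is positive. It is expected to hold in every degree.

For $f=X^3+2$, Hooley \cite{Ho3} expressed $\nu/m$ through Kloosterman fractions. The resulting sums are too short for completion, and he assumed a hypothesis to bound them. D. R. Heath-Brown \cite{HB3} bounded them unconditionally by keeping only those ideals for which the modulus of the Kloosterman sum factorizes well. This sufficed for his work on the largest prime factor of $n^3+2$. M. Welsh \cite{We} extended the parametrization to all degrees. We know of no published proof of \eqref{DFI} for a polynomial of degree greater than two.

We shall prove \eqref{DFI} for all cubics, with a saving of a power of $x$. Let $K=\mq(\theta)$ be a cubic field with ring of integers $\OO$, and let $\ell$ be the positive integer fixed in Section \ref{sec:phase}. If an ideal $\fn$ is coprime to $\ell$ and there is a $\nu\in\mz$ with $\nu\equiv\theta \bmod\fn$, we put $\rho(\fn)=e(\nu/\N(\fn))$. Otherwise we put $\rho(\fn)=0$. Our first result concerns sums of $\rho$ over the multiples of an ideal.

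\begin{theorem}\label{thm1}
For every $\varepsilon>0$ there is a $\delta>0$ such that
\begin{equation}\label{typeI}
\sum_{\N(\fa)\le A}\Big|\sum_{B<\N(\fb)\le B'}\rho(\fa\fb)^h\Big|\ll AB^{1-\delta}
\end{equation}
whenever $A^\varepsilon\le B\le A$, $B'\le2B$ and $1\le h\le B^\delta$.
\end{theorem}

The range includes $A=B$. This allows us to estimate every term of a combinatorial identity for the primes, with nothing discarded, and leads to our second result.

\begin{theorem}\label{thm2}
There is an absolute constant $\delta>0$ such that, for every irreducible cubic $f\in\mz[X]$,
\begin{equation}\label{main}
\sum_{p\le x}S_h(p)\ll_f x^{1-\delta}\qquad(1\le h\le x^\delta).
\end{equation}
Consequently the fractions $\nu/p$ with $p\le x$ and $f(\nu)\equiv0 \bmod p$ have discrepancy $O_f(x^{-\delta/2})$.
\end{theorem}

For fixed $h$, the bound \eqref{main} persists when $p$ is confined to a residue class modulo a fixed $q$. To see this, apply it to the minimal polynomials of the numbers $h\theta+k/q$, and use $e(k\bar q/p)=e(-k\bar p/q)+O(1/p)$. For example, the cube root $2^{(2p-1)/3}$ of $2$ is equidistributed modulo the primes $p\equiv2 \bmod3$.

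To prove Theorem \ref{thm1}, we let the generators of $\fa$ and $\fb$ move along lines at the same time. On such a pair of lines $\rho$ is essentially periodic, and its period is made up of three resultants. One belongs to $\fb$, one to $\fa$, and one is mixed. We choose the lines so that the first is smooth and the third has a large smooth divisor, and a large sieve inequality shows that such lines still represent the whole sum. The large primes that remain are removed by H\"older's inequality.

The restriction to well-factorable moduli is the idea of \cite{HB3}. Sampling a function along lines by a second moment argument is familiar from \cite{CG}, and our use of H\"older's inequality is in the spirit of A. A. Karatsuba \cite{Ka}. The exponent $\delta$ is very small and we do not compute it. The argument does not treat degrees greater than three.

\subsection{Notations}
We write $e(t)=\exp(2\pi it)$. For $t\in\mq_p$ with fractional part $\{t\}_p$ we put $\mathbf e_p(t)=e(\{t\}_p)$, so that $e(t)=\prod_p\mathbf e_p(t)$ for $t\in\mq$.

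\noindent $\N$ is the norm to $\mq$, taken with its sign for elements.

\noindent An integer is $Y$-smooth if none of its prime factors exceeds $Y$.

\noindent $\|\xi\|$ is the distance from $\xi\in\mr^n$ to $\mz^n$ in the maximum norm, and $\widehat g(\xi)=\sum_yg(y)e(\xi\cdot y)$.

\noindent $U$ is a fixed smooth radial function with $0\le U\le1$, equal to $1$ on the unit ball and supported in the ball of radius $2$.

\noindent Implied constants may depend on $\theta$, $\ell$ and the exponents chosen below. The letter $c$ denotes a positive constant that may change from line to line.

\section{Preliminaries}

\subsection{The Weyl phase}\label{sec:phase}
We fix integral representatives of the ideal classes of $K$, none of them divisible by a rational prime. We choose $\ell$ divisible by their norms, such that $\ell\theta\in\OO$ and the conjugates of $\theta$ are pairwise incongruent modulo every prime ideal $\fP\nmid\ell$ of the normal closure. If $p\nmid\ell$, then $p$ is unramified and $\OO_p=\OO\otimes\mz_p$ equals $\mz_p[\theta]$. Hence, for $\fn$ coprime to $\ell$, we have $\rho(\fn)\ne0$ exactly when the group $\OO/\fn$ is cyclic.

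Let $\OO^\vee$ be the dual of $\OO$ under the trace form. We identify $\OO$ and $\OO^\vee$ with $\mz^3$ by dual bases, and write $|\cdot|$ for the Euclidean length. Let $\mathcal D$ be the usual fundamental cone for the units of norm $1$, acting on the points of positive norm in $K\otimes\mr$. Every non-zero ideal is uniquely of the form $a\fc^{-1}$, where $\fc$ is a representative and $a\in\fc\cap\mathcal D$. All conjugates of such an $a$ have size $\asymp\N(a)^{1/3}$. The cone is defined by linear inequalities in the logarithms of the conjugates. So any line meets a set $\{a\in\mathcal D:B_1<\N(a)\le B_2\}$ in $O(1)$ intervals.

Now let $\fc$ be a product of two representatives, and let $n_0=\N(\fc)$. For $\gamma\in\OO$ we put
\[
\varphi(\gamma)=e\Big(\frac{n_0\nu}{\N(\gamma)}\Big)
\]
if $\fn=\gamma\fc^{-1}$ is a non-zero integral ideal coprime to $\ell$ and $\nu\equiv\theta \bmod\fn$ for some $\nu\in\mz$. Otherwise we put $\varphi(\gamma)=0$. Thus $\varphi(\gamma)=\rho(\fn)$ when $\N(\gamma)>0$.

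\begin{lemma}\label{lem:period}
Let $\gamma,\beta\in\OO[t]$ and $G\in\mz[t]$. Suppose that $D\theta=G+\gamma\beta$, where $D$ is a non-zero multiple of $\ell$, and put $m=\N(\gamma)\in\mz[t]$. For each $p\mid D$ there is a function $F_p$ on $\mz$, with $|F_p|\le1$ and period $p^{\ord_p(n_0D)}$, such that
\[
\varphi(\gamma(t))=e\Big(\frac{n_0G(t)}{Dm(t)}\Big)\prod_{p\mid D}F_p(t)\qquad\text{if }m(t)\ne0.
\]
Moreover,
\begin{equation}\label{Fp}
F_p(t)=\mathbf e_p\Big(-\frac{n_0G(t)}{Dm(t)}\Big)\qquad\text{if }p\nmid\ell m(t).
\end{equation}
\end{lemma}

\begin{proof}
The condition $\varphi(\gamma(t))\ne0$ is local. At $p\mid\ell$ it says that $\gamma\OO_p=\fc\OO_p$. At $p\nmid\ell$ it says that $\nu-\theta\in\gamma\OO_p$ for some $\nu\in\mz_p$, which is then unique modulo $m$. Put $F_p=0$ if the condition at $p$ fails. Otherwise put $F_p=\mathbf e_p(n_0\kappa)$, where $\kappa=(\nu-G/D)/m$ and we take $\nu=0$ if $p\mid\ell$. For $p\nmid D$ we may take $\nu=G/D$, so that $F_p=1$. This gives both formulas, and only the periodicity remains.

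If $p\mid\ell$, the class of $t$ modulo $p^{\ord_p(n_0D)}$ determines $\gamma$ modulo $p\fc\OO_p$. When the condition holds, it also determines $G$ and the unit $m/n_0$ modulo $D\mz_p$. So it determines $F_p$.

If $p\nmid\ell$, put $\gamma^*=m/\gamma\in\OO[t]$. The group $\OO_p/\gamma$ is cyclic exactly when $\gamma^*\notin p\OO_p$. In that case
\[
\kappa\gamma^*=\frac{\nu-\theta}{\gamma}+\frac\beta D\equiv\frac\beta D \bmod\OO_p .
\]
Since $\gamma^*$ is primitive, this shows that $D\kappa\in\mz_p$, and that $\kappa$ modulo $\mz_p$ is determined by $\gamma^*$ and $\beta$ modulo $D\OO_p$.
\end{proof}

\subsection{Pairs and their resultants}\label{sec:pairs}
We denote the conjugates of $a\in K$ by $a^{(1)},a^{(2)},a^{(3)}$, and the discriminant of $K$ by $d_K$. For $y=(u,u')$ and $z=(v,v')$ in $\OO^2$, we set
\[
[y,z]_{ij}=u^{(i)}v'^{(j)}-u'^{(i)}v^{(j)},\qquad
P(y,z)=\prod_{i\ne j}[y,z]_{ij},\qquad
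I(z)=\sqrt{d_K}\prod_{i<j}[z,z]_{ij}.
\]
Both $P$ and $I$ are polynomials over $\mz$ in the coordinates. We also write $m_y=\N(su+tu')$ and $m_z=\N(sv+tv')$.

Write $K\otimes K=K\times L$, where the first projection is multiplication. Then $L$ is a sextic field or a product of two copies of $K$. We regard it as a $K$-algebra through the first tensor factor, and denote its maximal order by $\OO_L$. Let $X(y,z)\in\OO_L$ be the image of $u\otimes v'-u'\otimes v$. Its conjugates are the $[y,z]_{ij}$ with $i\ne j$, so that $\N(X(y,z))=P(y,z)$.

In terms of conjugates, the $K$-linear map $y\mapsto X(y,z)$ consists of three blocks, with determinants $\pm[z,z]_{jk}$. If $I(z)\ne0$ it is therefore injective, and its image $\Lambda_z$ satisfies
\begin{equation}\label{index}
[\OO_L:\Lambda_z]=c_K|I(z)|
\end{equation}
for a constant $c_K\in\mq$. In the same way, $z\mapsto X(y,z)$ is injective if $I(y)\ne0$.

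Let $\gamma$ be one of the binary forms $sv+tv'$ and $(su+tu')(sv+tv')$, and let $n\in\{1,2\}$ be its degree. Put $m=\N(\gamma)$. Let $R_{ij}$ be the resultant of $\gamma^{(i)}$ and $\gamma^{(j)}$. Up to sign, it is $[z,z]_{ij}$ if $n=1$ and $[y,y]_{ij}[z,z]_{ij}[y,z]_{ij}[y,z]_{ji}$ if $n=2$. Hence $\Delta=\prod_{i\ne j}R_{ij}$ is given by
\begin{equation}\label{Delta}
\Delta=\pm I(z)^2/d_K\quad(n=1),\qquad \Delta=\pm\big(I(y)I(z)P(y,z)/d_K\big)^2\quad(n=2).
\end{equation}
We assume that $\Delta\ne0$. There are forms $V_{ij}$ of degree $n-1$ such that $V_{ij}\gamma^{(j)}\equiv R_{ij}s^{2n-1}$ modulo $\gamma^{(i)}$. They and the quotients are given by universal integral polynomials in the coefficients of $\gamma^{(i)}$ and $\gamma^{(j)}$. We define
\begin{equation}\label{G}
D=\ell\Delta s^6,\qquad G=\ell\Delta s^{8-4n}\sum_i\theta^{(i)}\prod_{j\ne i}\frac{V_{ij}\gamma^{(j)}}{R_{ij}}.
\end{equation}
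The sextic form $G$ is integral and Galois invariant, so $G\in\mz[s,t]$. By construction,
\begin{equation}\label{bezout}
D\theta=G+\gamma\beta\qquad\text{with }\beta\in\OO[s,t].
\end{equation}
Thus Lemma \ref{lem:period} applies for each fixed integer $s\ne0$.

\begin{lemma}\label{lem:local}
Let $p\nmid6\ell s$.

\noindent\textup{(i)} Suppose that $\ord_p\Delta=2$ and that $p$ does not divide the coefficient of $t^{3n}$ in $m$. Then $p$ divides $G$, and the reduction of $G/(pm)$ in $\mathbb F_p(t)$ is not a polynomial.

\noindent\textup{(ii)} Suppose that $p\nmid I(z)$. Then $G\equiv m_zk$ modulo $p^{\ord_pD}$ for some cubic form $k\in\mz[s,t]$.
\end{lemma}

\begin{proof}
Fix a prime $\fP$ above $p$ in the normal closure.

(i) We have $R_{ji}=\pm R_{ij}$. So $R_{ij}$ has valuation $1$ for exactly one unordered pair $\{i,j\}$, and the other resultants are units. By \eqref{G}, $p$ divides $G$. Suppose that $G/p\equiv mk \bmod p$ with $k\in\mz[t]$. Then $g=(G-pmk)/D$ lies in $\mz_p[t]$. By \eqref{bezout}, $\gamma$ divides $g-\theta$. The quotient is $p$-integral, because the leading coefficient of $\gamma$ is a unit. Evaluating $g$ at a common root of $\gamma^{(i)}$ and $\gamma^{(j)}$ modulo $\fP$, we obtain $\theta^{(i)}\equiv\theta^{(j)} \bmod\fP$. This contradicts $p\nmid\ell$.

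(ii) The three zeros of $m_z$ are distinct modulo $\fP$. By \eqref{bezout}, $G$ vanishes at each of them modulo $\Delta$. After a unimodular change of variables, the leading coefficient of $m_z$ is a unit at $p$. The remainder of $G$ on division by $m_z$ then has degree at most $2$, and so it vanishes modulo $\Delta\mz_p=D\mz_p$.
\end{proof}

\subsection{Two standard estimates}
The first is a form of the $q$-analogue of van der Corput's method \cite{HB1,GR}.

\begin{lemma}\label{lem:vdc}
Let $N\le T^C$ and $\psi=\prod_{p\mid N}\psi_p$, where $|\psi_p|\le1$ and $\psi_p$ has period $p^{\ord_pN}\le T^{1/4}$. Suppose that, for one prime $p_0\mid N$, we have $\psi_{p_0}(t)=e(\mathcal R(t)/p_0)$ outside at most $C$ classes modulo $p_0$. Here $\mathcal R\in\mathbb F_{p_0}(t)$ has degree at most $C$ and is not a polynomial. Then $\sum_{|t|\le T}\psi(t)\ll_C Tp_0^{-c}$, where $c=c(C)>0$.
\end{lemma}

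\begin{proof}
At a cost of $O(T/p_0)$, we may assume that $\psi_{p_0}=e(\mathcal R/p_0)$ everywhere, with the value $0$ at the poles. Group the other factors into $n\ll_C1$ functions, with periods $q_1,\dots,q_n\le T^{1/2}$ coprime to $p_0$. We replace $t$ by $t+kq_i$, average over $1\le k\le p_0$, and apply Cauchy's inequality. This removes the $i$-th function and preserves the periods of the others. After $n$ steps,
\[
\Big|\frac1T\sum_{|t|\le T}\psi(t)\Big|^{2^n}\ll\frac{p_0}{T^{1/2}}+\frac1{p_0^{n+1}}\sum_{\mathbf k\in\mathbb F_{p_0}^n}\Big|\sum_{t\in\mathbb F_{p_0}}e\Big(\frac1{p_0}\sum_{\boldsymbol\epsilon\in\{0,1\}^n}(-1)^{|\boldsymbol\epsilon|}\mathcal R(t+\boldsymbol\epsilon\cdot\mathbf k)\Big)\Big|,
\]
where poles are omitted. A finite pole of $\mathcal R$ remains a pole of the alternating sum for all but $O(p_0^{n-1})$ vectors $\mathbf k$. For these vectors the sum over $t$ is $O(p_0^{1/2})$, by Weil's bound \cite{Weil} for a non-constant rational function of bounded degree.
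\end{proof}

\begin{lemma}\label{lem:poly}
Let $\cP$ be a fixed integral polynomial without repeated non-constant factors, homogeneous in each of several blocks of variables. Let $2\le V\le Y$, and let each block range over the integer points of a ball of radius at least $Y^4$. Write $\cP^\sharp$ for the product of these radii, raised to the corresponding degrees. Then, outside a proportion $O(V^{-c})$ of the points,
\[
|\cP|\ge\cP^\sharp/V\qquad\text{and}\qquad d^2\nmid\cP\ \text{ for every $Y$-smooth }d\ge V.
\]
The exponent $c$ depends only on the degree and the number of variables.
\end{lemma}

\begin{proof}
After rescaling, the first assertion is the usual bound for the measure of the set on which a non-zero polynomial is small. For the second we may assume that $V\le d\le VY$. Let $\varrho(q)$ be the density of the zeros of $\cP$ modulo $q$. We have $\varrho(p^k)\ll p^{-ck}$. We also have $\varrho(p^2)\ll p^{-2}$, because the singular locus of $\cP=0$ has codimension at least two in affine space. Hence $\sum_d\varrho(d^2)d^{c'}$ converges for some $c'>0$, and $\sum_{d\ge V}\varrho(d^2)\ll V^{-c'}$.
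\end{proof}

\subsection{Products of small primes}\label{sec:M}
Let $F$ be $K$ or $L$, let $Z$ be large, and let $Z\le M\le Z^{O(1)}$. Suppose first that $F$ is a field of degree $d$. Choose $k$ with $M^{d/k}\in[Z,Z^2]$. For $1\le i\le k$, let $\pi_i$ run over the principal ideals of prime norm in $(2^iM^{d/k},2^{i+1}M^{d/k}]$. We represent each by one generator whose conjugates have comparable sizes. Let $\cM_F(M)$ be the set of products $\pi_1\cdots\pi_k$. If $F$ is a product of two fields, we do this in each factor, using disjoint ranges of $i$.

The elements of $\cM_F(M)$ generate distinct ideals, and all their conjugates have size $\asymp M$. Their norms are square-free, with all prime factors in $[Z,Z^3]$. By the prime ideal theorem, there are $M^{[F:\mq]}Z^{o(1)}$ of them.

\begin{lemma}\label{lem:w}
Let $H=Z^8M$ and $\cM=\cM_K(M)$. Put $w(0)=0$ and
\[
w(\eta)=\frac1{|\cM|}\sum_{\substack{\mu\in\cM\\ \eta\in\mu\OO^\vee}}|\N(\mu)|\qquad(0\ne\eta\in\OO^\vee).
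\]
Then $w(\eta)\le Z^{o(1)}$ for $|\eta|\le2H$, and uniformly for $\xi\in K\otimes\mr$ we have
\[
\sum_{\eta}(w(\eta)-1)U(\eta/H)e(\Tr(\xi\eta))\ll H^3Z^{-1/2}.
\]
\end{lemma}

\begin{proof}
The first claim holds because $\eta$ has $O(1)$ prime factors of norm at least $Z$. By Poisson summation, the sum equals
\[
\frac{H^3}{|\cM|}\sum_{\mu}\ \sum_{\zeta\in\mu^{-1}\OO\setminus\OO}\widetilde U(H(\zeta-\xi))+O(M^3),
\]
where $\widetilde U$ is the Fourier transform of $U$. The points of $\mu^{-1}\OO$ are $\gg Z^8/H$ apart. So it suffices to bound the proportion of $\mu$ for which some such $\zeta$ lies within $Z/H$ of $\xi$.

For such a $\mu$ there is an index $i$ such that $\mu'\zeta\notin\OO$, where $\mu'=\mu/\pi_i$. Fix $i$ and $\mu'$. Two different values $\pi,\tilde\pi$ of $\pi_i$ would give two distinct points of $(\pi\tilde\pi)^{-1}\OO$ within $O(Z^{-7})$ of $\mu'\xi$. This is impossible, since the points of that lattice are $\gg Z^{-2}$ apart. The proportion is therefore $O(Z^{-1}\log Z)$.
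\end{proof}

\section{Strategy for the proof of Theorem \ref{thm1}}\label{sec:strategy}

We prove the following companion of Theorem \ref{thm1} at the same time.

\begin{lemma}\label{lem:short}
There is an absolute constant $\delta_0>0$ with the following property. Let $B'\le2B$ and $\N(\fd_1)\ne\N(\fd_2)$, and suppose that $1\le h,\N(\fd_1),\N(\fd_2)\le B^{\delta_0}$. Then
\[
\sum_{B<\N(\fb)\le B'}\rho(\fd_1\fb)^h\ll B^{1-\delta_0},\qquad
\sum_{B<\N(\fb)\le B'}\rho(\fd_1\fb)^h\,\overline{\rho(\fd_2\fb)^h}\ll B^{1-\delta_0}.
\]
\end{lemma}

We refer to Theorem \ref{thm1} as case (a), and to these two sums as cases (b) and (c). In case (a) we put $x=A$. In the other two cases we put $x=B$ and $\varepsilon=1$. We assume that $x$ is large, and we set
\[
R=B^{1/3},\quad Q=x^{\kappa_1},\quad E=Q^{1000},\quad Z=Q^{C_1},\quad Y=Z^{30},\quad J=x^{\kappa_2}.
\]
The exponents are chosen in the following order. First, $C_1$ is a large absolute constant. Next, $\kappa_1=\kappa_1(\varepsilon)$ is so small that every absolutely bounded power of $Y$ occurring below is less than $R^{1/10}$. Last, $\kappa_2\le\kappa_1/100$ is chosen in Section \ref{sec:proof1}. We assume that $h,\N(\fd_1),\N(\fd_2)\le Q$.

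The notation $V\lesssim V'$ means $V\ll J^CV'$ for an absolute constant $C$. It absorbs factors $x^{o(1)}$. We fix a prime $\varpi\asymp Q^{12}$ and put
\[
H=RQ^{-5},\qquad W=J^4(H\varpi)^{1/2},\qquad T=J^4R(H\varpi)^{-1/2},\qquad W_1=J^{10}A^{1/3}/T,
\]
where $W_1$ occurs in case (a) only. Then
\begin{equation}\label{sizes}
W_1\ge W\asymp TQ^7,\qquad W^6\lesssim Q^{24}H^3\varpi,\qquad H\varpi T^2\lesssim R^2.
\end{equation}

Let $\cS(T)$ be the set of $(s,t)\in\mz^2$ with $TJ^{-9}\le\max(|s|,|t|)\le T$ and $\gcd(s,t)\le J^9$. Let $\cS^*(T)$ be the subset of coprime pairs. We shall write the generators of $\fa$ and $\fb$ as $su+tu'$ and $sv+tv'$, with the same pair $(s,t)$. The following large sieve inequality allows us to attach weights to $y=(u,u')$ and $z=(v,v')$.

\begin{lemma}\label{lem:LS}
Let $T_0\ge Q^2$ and $T_0Q^4\le W_0\le x$. Let $g$ be a function on $\mz^3\times\mz^3$ with $|g|\le1$, supported on $|y|\le W_0$. Let $\fM$ be the set of $\xi\in(\mr/\mz)^3$ such that $\|q\xi\|\le Q^4/(T_0W_0)$ for some $1\le q\le Q^3$. Then $\fM$ has measure $O(Q^{15}(T_0W_0)^{-3})$, and
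\[
\sum_{(s,t)\in\cS(T_0)}\int_{\xi\notin\fM}|\widehat g(s\xi,t\xi)|^2\dif\xi\lesssim\frac{W_0^9}{T_0Q}.
\]
\end{lemma}

\begin{proof}
The bound for the measure is clear. We need two elementary facts.

First, let $(s,t)\in\cS(T_0)$ and $d=\gcd(s,t)$. If $\|s\xi\|,\|t\xi\|\le\sigma<1/(2T_0)$, then
\begin{equation}\label{fact1}
\|d\xi\|\le J^{18}\sigma/T_0.
\end{equation}
Indeed, the integer vectors $k,l$ nearest to $s\xi,t\xi$ must satisfy $tk=sl$.

Second, let $\sigma\le Q^{-2}$, and suppose that $\|t\alpha-\alpha_0\|\le\sigma$ for $\gg T_0/Q$ integers $|t|\le T_0$. Then
\begin{equation}\label{fact2}
\|q\alpha\|\ll Q^2\sigma/T_0\qquad\text{for some }1\le q\ll Q.
\end{equation}
Indeed, two of these integers differ by some $q\ll Q$, and then $\sigma'=\|q\alpha\|\le2\sigma$. If $\sigma'>0$, each class modulo $q$ contains $\ll(1+\sigma'T_0/q)\sigma/\sigma'$ of them. Hence $T_0/Q\ll q\sigma/\sigma'+T_0\sigma$, which gives \eqref{fact2}.

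Since $g(y)=g(y)U(y/W_0)$, we have, up to a negligible error,
\[
|\widehat g(\zeta)|^2\ll W_0^6\int_{\|\zeta'-\zeta\|\le J/W_0}|\widehat g(\zeta')|^2\dif\zeta'.
\]
Also $\int|\widehat g|^2\ll W_0^6$. Fix $\zeta'=(\alpha,\beta)$, and let $\Xi_{s,t}$ be the set of $\xi\notin\fM$ with $\|s\xi-\alpha\|,\|t\xi-\beta\|\le J/W_0$. By \eqref{fact1}, applied to differences, $\Xi_{s,t}$ has measure $\lesssim(T_0W_0)^{-3}$. It is therefore enough to show that at most $T_0^2/Q$ of these sets are non-empty.

If $\Xi_{s,t}$ is non-empty, then $\|t\alpha-s\beta\|\le2JT_0/W_0$. Suppose that this happens for more than $T_0^2/Q$ pairs. We apply \eqref{fact2} once with $s$ fixed and once with $t$ fixed. This gives a $q\ll Q^2$ with $\|q\alpha\|,\|q\beta\|\ll Q^3J/W_0$. Any $\xi\in\Xi_{s,t}$ then satisfies $\|sq\xi\|,\|tq\xi\|\ll Q^3J/W_0$. By \eqref{fact1} it lies in $\fM$, which is a contradiction.
\end{proof}

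Let $\mathcal B$ be the set of primitive vectors $b\in\OO$ with $C^{-1}R\le|b|\le CR$, where $C$ is a large constant. Our next lemma covers $\mathcal B$ evenly by lattices $\Pi_z=\mz v+\mz v'$ for which $I(z)$ is smooth. We call a positive integer \emph{medium} if all its prime factors lie in $[Z,Z^3]$.

\begin{lemma}\label{lem:planes}
There are a set $\cZ$ of $O(H^3\varpi)$ pairs $z\in\OO^2$ with $|z|\le W$, and weights $0\le\omega(z)\lesssim1$, with the following properties.

\noindent\textup{(i)} For $z\in\cZ$ we have $I(z)=rk$, with $r$ medium and $k$ an integer, $0<|k|\le Y$. Each value of $I$ is taken $\lesssim\varpi$ times on $\cZ$.

\noindent\textup{(ii)} If $z\in\cZ$ and $sv+tv'\in\mathcal B$, then $(s,t)\in\cS^*(T)$.

\noindent\textup{(iii)} There is a constant $c_0>0$ such that
\[
\sum_{b\in\mathcal B}\Big|1-\frac{|b|}{c_0H^2}\sum_{\substack{z\in\cZ\\ b\in\Pi_z}}\omega(z)\Big|\ll R^3J^{-1/2}.
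\]
\end{lemma}

Now fix $z$. There are about $W_1^6$ choices of $y$, so by congruences alone we can give $P(y,z)$ a medium divisor slightly smaller than $W_1^6$. We need one slightly larger than $W_1^6$, so that there are fewer possible cofactors than pairs $z$. The next lemma achieves this on average over $z$.

\begin{lemma}\label{lem:weights}
In case \textup{(a)} there are functions $w_z$ \textup{(}$z\in\cZ$\textup{)} on $\{y\in\OO^2:|y|\le2W_1\}$, with $0\le w_z\lesssim1$, that have the following properties.

\noindent\textup{(i)} If $w_z(y)\ne0$, then $P(y,z)=rk$, with $r$ medium and $k$ an integer, $0<|k|\le W^6Z^{-9/10}$.

\noindent\textup{(ii)} Put $g_z(y)=(w_z(y)-1)U(y/W_1)$. Let $\epsilon_zW_1^6$ be the supremum of $|\widehat g_z(\zeta)|$ over the $\zeta$ with $\|q\zeta\|\le Q^4/W_1$ for some $1\le q\le Q^3$. Then $\sum_{z\in\cZ}\epsilon_z\ll W^6Q^{-50}$.
\end{lemma}

It then remains to sum over $t$. Write $\fd_1$ and $\fd_2$ in terms of elements $d_1,d_2\in\mathcal D$, as in Section \ref{sec:phase}. With $b=sv+tv'$, the function to be summed is
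\[
F(t)=\varphi\big((su+tu')b\big)^h,\qquad F(t)=\varphi(d_1b)^h,\qquad F(t)=\varphi(d_1b)^h\,\overline{\varphi(d_2b)^h}
\]
in cases (a), (b) and (c) respectively. Each $\varphi$ is taken with the ideal $\fc$ that belongs to the classes concerned. We put
\[
\cP=s\,\N(u')\N(v')I(y)I(z)P(y,z)\ \text{ in case (a)},\qquad \cP=s\,\N(v')I(z)\ \text{ otherwise}.
\]
The variables range over $|s|\le T$, $|y|\le2W_1$ and $|z|\le W$. In cases (b) and (c), every mention of $y$ is to be omitted. We call $(s,y,z)$ \emph{good} if
\begin{itemize}
\item[(G1)] $|\cP|\ge\cP^\sharp/Z$;
\item[(G2)] $d^2\nmid\cP$ for every $Y$-smooth $d\ge Z$;
\item[(G3)] no prime $p>Y$ divides both $s$ and $\cP/s$, or both $\N(u)$ and $\N(u')$.
\end{itemize}
Over $\mathbb C$, the polynomial $\cP$ is a product of distinct coordinates and $2\times2$ determinants. So Lemma \ref{lem:poly} applies to (G1) and (G2). For (G3), a non-zero $s$ or $\N(u')$ has $O(1)$ prime factors $p>Y$. Each of them divides the other quantity for a proportion $O(1/Y)$ of the remaining variables. Hence
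\begin{equation}\label{bad}
\text{the proportion of triples that are not good is }O(Z^{-c}),
\end{equation}
with an absolute constant $c>0$.

\begin{lemma}\label{lem:lines}
There is a $\delta_1>0$, independent of $\kappa_2$, with the following property. Fix $s$, $y$ and coefficients $\lambda_t\ll1$. Consider the $z\in\cZ$ such that $(s,y,z)$ is good and, in case \textup{(a)}, $w_z(y)\ne0$. All but at most $W^6Z^{-1/4}$ of them satisfy
\[
\max_{\tau\le T}\Big|\sum_{-T\le t\le\tau}\lambda_tF(t)\Big|\le Tx^{-\delta_1}.
\]
\end{lemma}

These three lemmas are proved in the next three sections.

\section{Proof of Lemma \ref{lem:planes}}

Let $w$ be the weight of Lemma \ref{lem:w}. For $b\in\mathcal B$, the lattice $b^\perp=\{\eta\in\OO^\vee:\Tr(\eta b)=0\}$ has covolume $|b|$. Let $c_0$ be the integral of $U$ over a plane through the origin. We first show that
\begin{equation}\label{radon}
\sum_{b\in\mathcal B}\Big|\sum_{\eta\in b^\perp}w(\eta)U(\eta/H)-\frac{c_0H^2}{|b|}\Big|\ll x^{o(1)}\frac{H^2R^2}{J}.
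\end{equation}

A primitive vector $e$ with $|e|\ll R$ is orthogonal to $O(R^2/|e|)$ vectors $b$. Hence $O(R^3/J^2)$ vectors $b$ have a shortest non-zero vector $e\in b^\perp$ with $|e|<R^{1/2}/J$. For each of them, the inner sum has $O(H^2/R+H/|e|)$ terms. Their contribution is thus $\ll x^{o(1)}(H^2R^2/J^2+HR^{5/2}/J)$, which is acceptable.

For every other $b$, the lattice $b^\perp$ has a reduced basis $(e_1,e_2)$ of length $O(JR^{1/2})$. This basis determines $b$ up to sign. Comparison with an integral gives
\[
\sum_{\eta\in b^\perp}U(\eta/H)=\frac{c_0H^2}{|b|}\Big(1+O\Big(\frac{JR^{1/2}}{H}\Big)\Big).
\]
It remains to bound $\sum_b|\sum_{s,t}g(se_1+te_2)|$, where $g(\eta)=(w(\eta)-1)U(\eta/H)$.

Put $W_0=J^2R^{1/2}$ and $T_0=J^2HR^{-1/2}$, so that $W_0=T_0Q^5$. Only pairs with $|s|,|t|\le T_0$ occur. The number of these outside $\cS(T_0)$ is $O(T_0^2/J^9)$, and they may be estimated trivially. What is left has the form
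\[
\sum_{(s,t)\in\cS(T_0)}\ \sum_{e_1,e_2}g_0(e_1,e_2)g(se_1+te_2)=\sum_{(s,t)\in\cS(T_0)}\int\widehat g(-\xi)\,\widehat g_0(s\xi,t\xi)\dif\xi,
\]
where $|g_0|\le1$ and $g_0$ is supported in the ball of radius $W_0$. On $\fM$ we use Lemma \ref{lem:w}. Off $\fM$ we use Cauchy's inequality and Lemma \ref{lem:LS}. The result is
\[
\lesssim T_0^2W_0^6\big(Q^{15}Z^{-1/2}+Q^{-1/2}\big)\lesssim H^2R^2Q^{-1/2}.
\]
This proves \eqref{radon} when $\kappa_2$ is small enough.

For $\eta\ne0$, write $\eta=k_0\eta_0$ with $k_0\ge1$ and $\eta_0$ primitive. The lattice $\eta^\perp\subset\OO$ has covolume $|\eta_0|$. We discard those $\eta$ for which it has a non-zero vector shorter than $H^{1/2}/J$. As above, there are $O(H^3/J^2)$ of them. Each is orthogonal to $O(R^2/|\eta_0|)$ vectors $b$, and $\sum_{0<|\eta|\le2H}|\eta_0|^{-2}\ll H\log H$. By Cauchy's inequality, we have discarded at most $x^{o(1)}H^2R^2/J$ pairs $(\eta,b)$. The remaining $\eta$ satisfy $|\eta_0|\gg H/J^2$ and $k_0\ll J^2$.

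Each vector of $\eta^\perp\setminus\varpi\eta^\perp$ lies in exactly one of the $\varpi+1$ sublattices of index $\varpi$. In particular this holds for each primitive vector. We discard the sublattices that contain a non-zero vector shorter than $(H\varpi)^{1/2}/J^3$. The lattice $\eta^\perp$ has $O(\varpi/J^4)$ such vectors, and none of them lies in $\varpi\eta^\perp$. Each sublattice contains $O(J^2R^2/(H\varpi))$ points of $\mathcal B$. So this step removes $O(H^2R^2/J^2)$ further pairs $(\eta,b)$.

Let $\cZ$ consist of one reduced basis $z=(v,v')$ for each sublattice that remains. Let $\omega(z)$ be the sum of $w(\eta)U(\eta/H)$ over the $O(J^2)$ vectors $\eta$ that give rise to it. We omit $z$ if $\omega(z)=0$. Then (iii) follows from \eqref{radon}. The lengths of $v$ and $v'$ lie between $J^{-3}(H\varpi)^{1/2}$ and $O(J^3(H\varpi)^{1/2})$. This gives $|z|\le W$ and (ii).

Finally, the linear form $b\mapsto\det(v,v',b)$ equals $\pm\varpi\Tr(\eta_0b)$. Hence $[z,z]_{23}=\pm\varpi\sqrt{d_K}\,\eta_0^{(1)}$, and similarly for the other indices. Therefore
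\[
I(z)=\pm d_K^2\varpi^3\N(\eta_0).
\]
For one of the $\eta$ giving rise to $z$, we have $\eta\in\mu\OO^\vee$ with $\mu\in\cM_K(H/Z^8)$. Since $k_0<Z$, we also have $\eta_0\in\mu\OO^\vee$. So $r=|\N(\mu)|$ divides $I(z)$, with quotient $O(\varpi^3Z^{24})$. Only $x^{o(1)}$ vectors $\eta_0$ of length at most $2H$ have a given norm, and (i) follows. \qed

\section{Proof of Lemma \ref{lem:weights}}

\subsection{Definition of the weights}
Put $M=W_1/E$ and $\cM=\cM_L(M)$. For $z\in\cZ$ and $\mu\in\cM$, let
\[
\Gamma_\mu=\{y\in\OO^2:X(y,z)\in\mu\OO_L\}.
\]
We call $\mu$ \emph{regular} for $z$ if $\N(\mu)$ is coprime to $[\OO_L:\Lambda_z]$ and $\Gamma_\mu$ has no non-zero vector shorter than $ME^{-1/10}$.

The first condition fails for a proportion $O(Z^{-1/2})$ of the $\mu$. To treat the second, note that a vector $y$ with $P(y,z)\ne0$ lies in $O(1)$ of the lattices $\Gamma_\mu$. Non-zero vectors with $P(y,z)=0$ exist only if $L$ is not a field. They lie in two real subspaces of dimension $3$, and each of them belongs to $O(M^3)$ of the lattices. The second condition therefore fails for $O(M^6E^{-3/10})$ elements $\mu$. So the proportion of irregular $\mu$ is $\lesssim E^{-3/10}$.

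Let $\mu$ be regular. Then $\Lambda_z+\mu\OO_L=\OO_L$, so $\Gamma_\mu$ has index $|\N(\mu)|\asymp M^6$ in $\OO^2$. By Minkowski's theorems, it has a non-zero vector $y_\mu$ of length $O(M)$, and a basis of vectors of length $O(ME^{1/2})$. The ball $|y|\le3W_1$ contains $O(E^6)$ of its points. Of these, $O(E^4)$ lie in any given subspace of dimension $3$.

Let $\fp$ run over the prime ideals of $\OO_L$ of prime norm in $(Z,2Z]$, and put $\sigma=\sum_\fp\N(\fp)^{-1}\asymp1/\log Z$. For $n\in\OO_L$, let $w^*(n)=\sigma^{-1}\#\{\fp:\fp\mid n\}$ if $\N(n)\ne0$, and $w^*(n)=0$ otherwise. We define
\[
w_z(y)=\frac1{|\cM|}\sum_{\substack{\mu\text{ regular}\\ y\in\Gamma_\mu}}|\N(\mu)|\,w^*\Big(\frac{X(y,z)}{\mu}\Big).
\]
Then $0\le w_z\le x^{o(1)}$. If $w_z(y)\ne0$, then some $r=|\N(\mu)|\N(\fp)$ divides $P(y,z)\ne0$, with quotient $O(W^6E^6/Z)$. This proves (i).

\subsection{The main term}
Suppose that $\|q\zeta\|\le Q^4/W_1$ with $q\le Q^3$, and put $\Phi(y)=U(y/W_1)e(\zeta\cdot y)$. We write $w^*=1+w^\flat$. As $q$ is coprime to $\N(\mu)$, the lattice $\Gamma_\mu$ maps onto $(\OO/q\OO)^2$. We split into classes modulo $q$ and compare with an integral. For regular $\mu$ this gives
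\[
|\N(\mu)|\sum_{y\in\Gamma_\mu}\Phi(y)=\sum_{y\in\OO^2}\Phi(y)+O(W_1^6Q^4E^{-1/2}).
\]

Put $H_1=\lfloor E^{1/2}\rfloor$, $n=X(y,z)/\mu$ and $n'=X(y_\mu,z)/\mu$. Then $|n|\ll WE$ and $|n'|\ll W$. For $1\le j\le H_1$, the shift $y\mapsto y+jqy_\mu$ changes $\Phi$ by $O(Q^4E^{-1/2})$. Averaging over these shifts, we obtain
\begin{equation}\label{shift}
\epsilon_zW_1^6\lesssim W_1^6E^{-3/10}+\sum_{\mu\text{ regular}}\ \sum_{\substack{y\in\Gamma_\mu\\|y|\le2W_1}}\max_{q\le Q^3}\Big|\frac1{H_1}\sum_{j\le H_1}w^\flat(n+jqn')\Big|.
\end{equation}
The double sum has $O(W_1^6)$ terms, each of them $\lesssim1$. We call $(n,n')$ \emph{exceptional} if the maximum exceeds $Q^{-100}$. To prove (ii), it suffices to show that $O(W^6W_1^6Q^{-60})$ triples $(z,\mu,y)$ give an exceptional pair.

\subsection{Counting exceptional pairs}
Let $(n,n')$ be uniformly distributed in the range $|n|\ll WE$, $|n'|\ll W$, and fix $q$. With probability $1-O(1/Z)$, no $\fp$ divides both $n$ and $n'$, and no $n+jqn'$ has norm zero. In that event
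\[
\sigma\sum_{j\le H_1}w^*(n+jqn')=\sum_\fp\iota_\fp,
\]
where $\iota_\fp$ is the indicator of the event that $\fp\nmid n'$ and $\fp\mid n+jqn'$ for some $j\le H_1$.

This event depends only on $(n,n')$ modulo $\fp$, and it has density $H_1(\N(\fp)-1)/\N(\fp)^2$. By the Chinese remainder theorem, any $2k$ of these events are independent, up to an error $Z^{O(k)}/W$. So the $2k$-th moment of $\sum_\fp\iota_\fp-\sigma H_1$ is $O_k(H_1^k)$. We take $k$ to be an absolute constant with $H_1^{k/2}\ge Z$. Then $|\sum_\fp\iota_\fp-\sigma H_1|\le H_1^{3/4}$ with probability $1-O(1/Z)$. After summing over $q$, we find that the number of exceptional pairs is
\begin{equation}\label{exc}
\ll Q^3Z^{-1}E^6W^{12}.
\end{equation}

\subsection{Counting triples}
We first discard the triples with $y\in Ky_\mu$ or $P(y,z)=0$. There are $O(W^6M^6E^4)$ of them. Next we discard those with
\[
|I(z)|<W^6Z^{-1/10}\qquad\text{or}\qquad\gcd(I(z),P(y,z))\ge Z^{1/10}.
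\]
Since $I(z)$ is $Y$-smooth, Lemma \ref{lem:poly} for the polynomial $I(z)P(y,z)$ shows that there are $O(W^6W_1^6Z^{-c})$ such pairs $(y,z)$. Each occurs with $O(1)$ values of $\mu$. Both losses are acceptable.

Now fix $(n,n')$, and consider the remaining triples that give this pair. The elements $n,n'$ are independent over $K$, and $\mu(\OO n+\OO n')\subset\Lambda_z$. So $[\OO_L:\Lambda_z]$ divides $\N(\mu)[\OO_L:\OO n+\OO n']$. By regularity, it divides the second factor. Hence, by \eqref{index} and Lemma \ref{lem:planes}(i), there are $\lesssim\varpi$ possibilities for $z$.

Given $z$, the element $\mu$ lies in the $\OO$-module $\Lambda'=\{\mu\in\OO_L:\mu n\in\Lambda_z\}$. The index $[\OO_L:n\OO_L+\Lambda_z]$ divides both $\N(n)$ and $[\OO_L:\Lambda_z]$, and $\N(n)$ divides $P(y,z)$. Therefore
\[
[\OO_L:\Lambda']=\frac{[\OO_L:\Lambda_z]}{[\OO_L:n\OO_L+\Lambda_z]}\gg W^6Z^{-1/5}.
\]
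The elements of $\cM$ have square-free norms, so none of them is divisible by a proper ideal of $\OO$. It follows that any two of them are independent over $K$. If $\Lambda'$ contains two, then it contains six independent vectors of length $O(M)$. Thus there are $O(1+Z^{1/5}M^6/W^6)$ possibilities for $\mu$.

Finally, $z$, $\mu$ and $n$ determine $y$. By \eqref{exc}, the number of remaining triples that give an exceptional pair is
\[
\lesssim Q^{15}E^6Z^{-4/5}W^6(W^6+M^6)\ll W^6W_1^6Z^{-1/2},
\]
since $W\le W_1$. This proves (ii). \qed

\section{Proof of Lemma \ref{lem:lines}}

\subsection{Separating the large primes}
Let $z$ be as in the lemma. We define $D$ and $G$ by \eqref{G}, with $n=2$ in case (a) and $n=1$ otherwise, and we apply Lemma \ref{lem:period}. In cases (b) and (c) we first multiply \eqref{bezout} by $\N(d_i)$, so that it applies to $d_i\gamma$.

By (G1), each irreducible factor of $\cP$ over $\mathbb C$ is $\gg1/Z$ times its largest possible size. So \eqref{G} gives $G/D\ll Z^{14}$ for $|t|\le T$. Only $O(Z^{16})$ integers $t$ have $|m(t)|\le Z^{16}$. For all other $t$, the factor $e(hn_0G/(Dm))$ is $1+O(1/Z)$.

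Let $\psi_z$ be the product of the local factors of $F$ at the primes $p\le Y$. By (G2), any power of such a prime that divides $\cP$ is at most $Z^2Y$. By \eqref{Delta}, each of these local factors therefore has period at most $Y^8\le T^{1/4}$.

Let $q$ be the largest divisor of $D$ composed of primes $p>Y$. These primes do not divide $I(z)$. In cases (b) and (c) they all divide $s$, and there we put $m_y=1$. We claim that, for $p\mid q$ and $p\nmid tm(t)$,
\begin{equation}\label{group}
\frac{G(t)}{m(t)}\equiv\frac{k_p(t)}{t^{18}m_y(t)} \bmod p^{\ord_pD},
\end{equation}
where $k_p\in\mz[t]$ has degree at most $21$. If $p\nmid s$, this follows from Lemma \ref{lem:local}(ii). If $p\mid s$, then (G3) gives $\ord_pD=6\ord_ps$ and $p\nmid\N(v')$. In that case $m_z\equiv\N(v')t^3 \bmod s$, and \eqref{group} follows from six terms of the geometric series for $1/m_z$.

Let $\mathcal T$ be the set of $|t|\le T$ with $\gcd(tm_y(t),q)=1$. The functions
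\[
\chi(t)=e\Big(\frac{k(t)\,\overline{t^{18}m_y(t)}}{q}\Big),\qquad k\in\mz[t],\quad\deg k\le21,
\]
form a group $\mathcal G$ of functions on $\mathcal T$. Here the bar denotes the inverse modulo $q$. The order of $\mathcal G$ is at most $q^{22}\le x^{O(1)}$. The essential point is that $\mathcal T$ and $\mathcal G$ depend on $z$ only through $q$.

The integer $q$ has $O(1)$ prime factors. By (G3) and the condition $p\nmid I(z)$, the polynomial $m$ does not vanish identically modulo any of them. So \eqref{Fp} and \eqref{group} give a $\chi_z\in\mathcal G$ such that
\begin{equation}\label{approx}
\sum_{|t|\le T}\big|F(t)-1_{\mathcal T}(t)\chi_z(t)\psi_z(t)\big|\ll T/Z.
\end{equation}

Let $r_z$ be the medium divisor of $P(y,z)$ given by Lemma \ref{lem:weights}(i) in case (a). In the other cases, let it be the medium divisor of $I(z)$ given by Lemma \ref{lem:planes}(i). If $p\mid r_z$, then $\ord_p\cP=1$ by (G2), and so Lemma \ref{lem:local}(i) applies. Hence, for $p\nmid m(t)$, the factor of $\psi_z$ at $p$ is $e(\mathcal R(t)/p)$, where $\mathcal R$ has bounded degree and is not a polynomial. Here we use that $h<p$. In case (c) we also use that $1/\N(\fd_1)-1/\N(\fd_2)$ is a unit at $p$.

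\subsection{Choice of a subfamily}
Put $\vartheta=x^{-\delta_1}$, where $\delta_1$ is so small that $\vartheta\ge Z^{-1/100}$. Suppose that the lemma fails for more than $W^6Z^{-1/4}$ pairs $z$. We round $\tau$ to a multiple of $TZ^{-1/20}$, keep the most frequent value, and absorb the cut-off into $\lambda_t$. This leaves $\gg W^6Z^{-3/10}$ pairs with $|\sum_t\lambda_tF(t)|\gg\vartheta T$.

In case (a), Lemma \ref{lem:weights}(i) shows that $\gg Z^{3/5}$ of these pairs have the same cofactor $P(y,z)/r_z$. By \eqref{Delta}, they have the same $q$. The element $X(y,z)$ determines $z$, so each value of $P(y,z)$ occurs $x^{o(1)}$ times. We can thus keep $Z^{1/2}$ pairs with the same $q$ and with distinct $r_z$. In cases (b) and (c), $q$ does not depend on $z$, and the same conclusion follows from Lemma \ref{lem:planes}(i).

Each $r_z$ has $O(1)$ prime factors. So these numbers involve at least $Z^c$ primes in all, where $c=c(\varepsilon)>0$. We may therefore keep $\gg Z^c$ pairs and attach to them distinct primes $p_z\mid r_z$. Join $z$ and $z'$ if $p_z$ divides the number $D$ belonging to $z'$. Each $D$ has $O(1)$ prime factors $p\ge Z$, so this graph has bounded average degree. We take an independent set $\cZ'$ in it, of size $N\gg Z^c$.

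Let $k$ be bounded, and suppose that $z_1,\dots,z_k$ and $z_1',\dots,z_k'$ are different multisets from $\cZ'$. Some $z$ occurs in them with different multiplicities. Lemma \ref{lem:vdc}, with $p_0=p_z$, gives
\begin{equation}\label{orth}
\sum_{|t|\le T}\prod_{i\le k}\psi_{z_i}(t)\overline{\psi_{z_i'}(t)}\ll TZ^{-c'},\qquad c'=c'(k,\varepsilon)>0.
\end{equation}

\subsection{Application of H\"older's inequality}
Choose $k=k(\varepsilon)$ with $N^k\ge x|\mathcal G|$. By \eqref{approx} and H\"older's inequality, there are numbers $\beta_z$ of modulus $1$ such that
\[
\vartheta^{2k}TN^{2k}\ll\sum_{t\in\mathcal T}\Big|\sum_{z_1,\dots,z_k\in\cZ'}\ \prod_{i\le k}\beta_{z_i}\chi_{z_i}(t)\psi_{z_i}(t)\Big|^2.
\]
We sort the $k$-tuples according to the element $\chi_{z_1}\cdots\chi_{z_k}$ of $\mathcal G$. We then cut these classes into at most $2|\mathcal G|$ blocks in all, each containing at most $2N^k/|\mathcal G|$ tuples. Cauchy's inequality over the blocks removes the functions $\chi_z$, and by positivity we may then extend the sum to all $|t|\le T$.

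At most $k!N^k$ pairs of tuples are permutations of each other. At most $2N^{2k}/|\mathcal G|$ other pairs lie in a common block, and to these we apply \eqref{orth}. It follows that
\[
\vartheta^{2k}\ll\frac{|\mathcal G|}{N^{2k}}\Big(N^k+\frac{N^{2k}}{|\mathcal G|}Z^{-c'}\Big)\ll x^{-1}+Z^{-c'}.
\]
This is false if $\delta_1$ is small enough in terms of $\varepsilon$. \qed

\section{Averaging over lines and the proof of Theorem \ref{thm1}}\label{sec:proof1}

We may fix the classes of $\fa$ and $\fb$, and write $\fa=a\fc_1^{-1}$ and $\fb=b\fc_2^{-1}$. We take $\fc=\fc_1\fc_2$ in the definition of $\varphi$. It suffices to bound
\[
\Sigma=\sum_{b\in\OO}\Omega(b)\Psi(b),\qquad\Psi(b)=\sum_a\alpha_a\varphi(ab)^h.
\]
Here $\Omega$ is the indicator function of the $b\in\mathcal D$ with $B<\N(b)/\N(\fc_2)\le B'$. The coefficients satisfy $|\alpha_a|\le1$. They are supported on the $a$ with $|a|\ll A^{1/3}$ for which $a\fc_1^{-1}$ is integral and coprime to $\ell$. By our choice of representatives, $\Psi(b)$ vanishes unless $b$ is primitive and lies in $\fc_2$. Lemma \ref{lem:planes} gives
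\begin{equation}\label{S1}
\Sigma=\frac1{c_0H^2}\sum_{z\in\cZ}\omega(z)\sum_{(s,t)\in\cS^*(T)}|b|\,\Omega(b)\Psi(b)+O(AR^3J^{-1/2}),
\end{equation}
where $b=sv+tv'$.

For $(s,t)\in\cS^*(T)$, put
\[
U_{s,t}(a)=\sum_{su+tu'=a}U(y/W_1),\qquad g_{z;s,t}(a)=\sum_{su+tu'=a}g_z(y).
\]
If $|a|\ll A^{1/3}$, the equation $su+tu'=a$ has a solution of length $O(W_1/J)$. We may add to it any vector $(tk,-sk)$ with $k\in\OO$. Hence $U_{s,t}(a)\gg(W_1/T)^3$. By the definition of $g_z$,
\begin{equation}\label{S2}
\Psi(b)=\sum_yw_z(y)U(y/W_1)\frac{\alpha_a\varphi(ab)^h}{U_{s,t}(a)}+O\Big(\frac{T^3A^{1/2}}{W_1^3}\|g_{z;s,t}\|_2\Big),
\end{equation}
where $a=su+tu'$.

The Fourier transform of $g_{z;s,t}$ is $\widehat g_z(s\xi,t\xi)$. We apply Lemma \ref{lem:LS} with $T_0=T$ and $W_0=2W_1$, and on $\fM$ we use the definition of $\epsilon_z$. This yields
\[
\sum_{(s,t)\in\cS^*(T)}\|g_{z;s,t}\|_2^2\lesssim\frac{W_1^9}{T}\big(Q^{-1}+Q^{15}\epsilon_z^2\big).
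\]
By Cauchy's inequality, Lemma \ref{lem:weights}(ii) and \eqref{sizes}, the error in \eqref{S2} contributes to \eqref{S1} an amount
\[
\lesssim\frac{R}{H^2}\,T^2A\sum_{z\in\cZ}\big(Q^{-1/2}+Q^8\epsilon_z\big)\lesssim AR^3Q^{-1/2}.
\]

In the main term we fix $s$ and $y$. We put $\lambda_t=(W_1/T)^3\alpha_a/U_{s,t}(a)$ if $(s,t)\in\cS^*(T)$ and $\alpha_a\ne0$, and $\lambda_t=0$ otherwise. These coefficients are bounded and do not depend on $z$. The function $t\mapsto|b|\,\Omega(b)$ has total variation $O(R)$. By partial summation, the main term is
\[
\lesssim\frac{R}{H^2}\frac{T^3}{W_1^3}\sum_{|s|\le T}\ \sum_{|y|\le2W_1}\ \sum_{\substack{z\in\cZ\\ w_z(y)\ne0}}\max_{\tau\le T}\Big|\sum_{-T\le t\le\tau}\lambda_tF(t)\Big|.
\]
We estimate the inner sum trivially for the triples that are not good, and for the exceptions in Lemma \ref{lem:lines}. By \eqref{bad} and \eqref{sizes}, we conclude that
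\[
\Sigma\ll AR^3\Big(J^{-1/2}+J^{C}\big(Q^{-1/2}+Q^{24}Z^{-c}+x^{-\delta_1}\big)\Big),
\]
with absolute constants $C$ and $c$. Since $C_1$ is large, we have $Q^{24}Z^{-c}\le Q^{-1}$. Since $\delta_1$ does not depend on $\kappa_2$, we may now choose $\kappa_2$ so small that the first term dominates. This proves Theorem \ref{thm1}.

For Lemma \ref{lem:short}, we take $\Psi(b)$ to be $\varphi(d_1b)^h$ or $\varphi(d_1b)^h\overline{\varphi(d_2b)^h}$. We may assume that the ideals $\fd_i$ involved are coprime to $\ell$, as the sums vanish otherwise. Then \eqref{S1} holds with $A$ replaced by $1$, and the step \eqref{S2} is not needed. We apply Lemma \ref{lem:lines} with $\lambda_t$ the indicator of $(s,t)\in\cS^*(T)$, and conclude as before. \qed

\section{Completion of the proof of Theorem \ref{thm2}}

Let $\theta$ be a zero of $f$. For all but finitely many $p$, the roots of $f$ modulo $p$ correspond to the prime ideals of norm $p$. Hence $S_h(p)=\sum_{\N(\fp)=p}\rho(\fp)^h$. By partial summation, it is enough to find an absolute $\delta>0$ such that
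\begin{equation}\label{goal}
\sum_{\N(\fn)\le x}\Lambda_K(\fn)\rho(\fn)^h\ll x^{1-\delta}\qquad(1\le h\le x^\delta),
\end{equation}
where $\Lambda_K$ is the von Mangoldt function of $K$.

We may assume that $\delta_0\le1/10$ in Lemma \ref{lem:short}. Put $\varepsilon=\delta_0/10$, and fix an integer $k_0>1/\varepsilon$. Let $\mu_0$ be the M\"obius function of $K$, restricted to ideals of norm at most $x^{1/k_0}$. Heath-Brown's identity \cite{HB2} is a formal identity of Dirichlet series, and so it holds for ideals. It states that
\[
\Lambda_K=\sum_{k=1}^{k_0}(-1)^{k-1}\binom{k_0}{k}\,\mu_0^{*k}*\log\N*1^{*(k-1)}
\]
on ideals of norm at most $x$.

We insert this in \eqref{goal} and confine the norm of each variable to a range $(N_i,2N_i]$. We may assume that $x^{3/4}\le\prod N_i\le x$. Call a variable \emph{long} if $N_i\ge x^\varepsilon$, and \emph{short} otherwise. A long variable has coefficient $1$ or $\log\N$. Any convolution of the coefficients is bounded by $x^{o(1)}$. There are three cases.

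Suppose first that at least two variables are long. Let $\fb$ be the shortest of them, with range $(B,2B]$, and let $\fa$ be the product of all the other variables. We cut $(B,2B]$ into $O(x^{\delta'})$ intervals of length $Bx^{-\delta'}$. On each interval we replace $\N(\fb)$ by a constant, both in the logarithm and in the condition $\N(\fa\fb)\le x$. The total error is $O(x^{1-\delta'+o(1)})$. Theorem \ref{thm1} applies to each interval with $A\asymp x/B$, and it saves a power of $x$ that does not depend on $\delta'$. For small $\delta'$ we obtain a power saving.

Suppose next that the product of the short $N_i$ is at least $x^\varepsilon$. Then some of them have a product $V\in[x^\varepsilon,x^{2\varepsilon}]$. Let $\fd$ be the product of the corresponding variables, and let $\fb$ be the product of the others. By Cauchy's inequality in $\fb$, the square of the sum is at most
\[
\frac{x^{1+o(1)}}{V}\sum_{\N(\fd_1),\N(\fd_2)\asymp V}\Big|\sum_{\N(\fb)\le x/\max(\N(\fd_1),\N(\fd_2))}\rho(\fd_1\fb)^h\,\overline{\rho(\fd_2\fb)^h}\Big|.
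\]
We estimate trivially the terms with $\N(\fd_1)=\N(\fd_2)$ or $\N(\fb)\le x^{1/2}$, and we apply Lemma \ref{lem:short} to the others. The result is
\[
\ll x^{2+o(1)}\big(V^{-1}+Vx^{-1/2}+x^{-\delta_0/2}\big),
\]
which is again a power saving.

In the remaining case, exactly one variable is long, and the product of the others has norm $O(x^\varepsilon)$. The long variable then has norm at least $x^{1/2}$. The first bound of Lemma \ref{lem:short} and partial summation give a power saving.

This proves \eqref{goal}, and with it \eqref{main}. None of the exponents depends on $f$. By the prime ideal theorem, the number of fractions $\nu/p$ with $p\le x$ is asymptotic to $x/\log x$. The bound for the discrepancy now follows from the Erd\H{o}s--Tur\'an inequality. \qed

\begin{thebibliography}{99}

\bibitem{CG} B. Chor and O. Goldreich, \emph{On the power of two-point based sampling}, J. Complexity \textbf{5} (1989), 96--106.

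\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. (2) \textbf{141} (1995), 423--441.

\bibitem{GR} S. W. Graham and C. J. Ringrose, \emph{Lower bounds for least quadratic non-residues}, Analytic Number Theory, Progr. Math., vol. 85, Birkh\"auser, Boston, 1990, 269--309.

\bibitem{HB1} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. \textbf{47} (1978), 149--170.

\bibitem{HB2} D. R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. \textbf{34} (1982), 1365--1377.

\bibitem{HB3} D. R. Heath-Brown, \emph{The largest prime factor of $X^3+2$}, Proc. London Math. Soc. (3) \textbf{82} (2001), 554--596.

\bibitem{Ho1} C. Hooley, \emph{On the number of divisors of quadratic polynomials}, Acta Math. \textbf{110} (1963), 97--114.

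\bibitem{Ho2} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika \textbf{11} (1964), 39--49.

\bibitem{Ho3} C. Hooley, \emph{On the greatest prime factor of a cubic polynomial}, J. Reine Angew. Math. \textbf{303/304} (1978), 21--50.

\bibitem{Ka} A. A. Karatsuba, \emph{Fractional parts of functions of a special form}, Izv. Math. \textbf{59} (1995), 721--740.

\bibitem{KS} E. Kowalski and K. Soundararajan, \emph{Equidistribution from the Chinese Remainder Theorem}, Adv. Math. \textbf{385} (2021), 107776.

\bibitem{To} \'A. T\'oth, \emph{Roots of quadratic congruences}, Internat. Math. Res. Notices (2000), no. 14, 719--739.

\bibitem{Weil} A. Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

\bibitem{We} M. Welsh, \emph{Parameterizing roots of polynomial congruences}, Algebra Number Theory \textbf{16} (2022), 881--918.

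\end{thebibliography}
\end{document}
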